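# Periods of cusp forms over function fields: functoriality, central values and higher derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a split reductive subgroup of a split semisimple group $G$ over a finite field. We study $H$-periods of cusp forms on $G$, of arbitrary level, over the function field of a curve.

In Part 1 we prove that the Langlands parameter of a form with non-zero period factors through a dual group attached to $G/H$. For a symmetric pair this is Nadler's dual group, twisted by an Arthur cocharacter.

In Part 2 we treat a class of pairs that contains the orthogonal Gross–Prasad pairs. For elliptic parameters we prove that a non-zero period forces a central $L$-value to be non-zero. More generally, special cycles on shtukas with $r$ legs compute the $r$-th central derivative, up to a factor independent of $r$.

## 1. Introduction

Uniqueness theorems for invariant functionals, such as those of Jacquet–Rallis [JR] and Aizenbud–Gourevitch [AG], are the local step in a global problem: which cusp forms on $G$ have a non-zero integral over $H$? For $(\mathrm{GL}_{2n},\mathrm{GL}_n\times \mathrm{GL}_n)$, the parameter must be symplectic and the central $L$-value must be non-zero [FJ]. Two conditions of this kind are expected in general [GGP, SV, BZSV].

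We prove that such conditions are necessary over function fields. The method is the same for all groups and all levels.

### 1.1. Main results

Let $C$ be a smooth projective geometrically connected curve over $\mathbb F_q$, with function field $K$ and adeles $\mathbb A$. Let $G$ be a split semisimple group over $\mathbb F_q$, let $H\subset G$ be a split connected reductive subgroup, and put $X=G/H$ and $k=\overline{\mathbb Q}_\ell$.

Fix a finite subscheme $N\subset C$. Let $\Gamma$ be the Weil group of $C-N$ and $\chi$ its cyclotomic character. V. Lafforgue [Laf] decomposes the cusp forms of level $N$ as $\bigoplus\mathfrak H_\sigma$, indexed by semisimple parameters $\sigma:\Gamma\to\widehat G(k)$. The period is
$$P(f)=\int_{H(K)\backslash H(\mathbb A)}f(h)\,dh .$$
In §3 we attach to $X$ a reductive subgroup $\widehat G_X^+\subset\widehat G\times\mathbb G_m$. It does not depend on $C$ or $N$.

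**Theorem A.** *Suppose that $P$ is non-zero on $\mathfrak H_\sigma$. Then a conjugate of $(\sigma,\chi^{-1/2})$ takes values in $\widehat G_X^+$.*

*Suppose also that $q$ is odd and $H=G^\theta$ for an involution $\theta$. Then, up to conjugacy,*
$$\sigma=\sigma_X\cdot 2\rho_X(\chi^{-1/2}),\qquad \sigma_X:\Gamma\to\widehat G_X(k).$$

Here $\widehat G_X$ is the dual group of [Nad]. The cocharacter $2\rho_X$ of $\widehat G$ is the sum of the positive roots of the centralizer of a maximal $\theta$-split torus.

For example, let $G$ be simply connected of type $E_6$ and $H$ of type $A_5\times A_1$. Then $\sigma$ factors through $F_4$.

Call $\sigma$ *elliptic* if its centralizer $S_\sigma$ is finite. If $\rho_X\ne0$, Theorem A shows that the period vanishes for all elliptic $\sigma$.

The second theorem depends on a *critical set* $D$ of coweights of $H$. This is an explicit condition on root data (Definition 6.1). Such a set gives a symplectic representation $\mathbb S=\bigoplus_{\nu\in D}V_\nu$ of $\widehat G$. For elliptic $\sigma$, let $j$ be the inclusion of $C-N$ in $C$ and put
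$$M=H^1(C_{\overline{\mathbb F}_q},j_*\mathbb S_\sigma),\qquad \Phi=q^{-1/2}\mathrm{Frob},\qquad \Lambda(s)=q^{\frac{\dim M}2(s-\frac12)}\det(1-q^{\frac12-s}\Phi\mid M).$$
Then $M$ is a quadratic space and $\Phi$ is an isometry. The function $\Lambda$ is the normalized numerator of $L(s,\sigma,\mathbb S)$, and has the same order at $s=\frac12$.

The $\sigma$-part of the cuspidal cohomology of shtukas is described by a representation $\mathfrak A_\sigma$ of $S_\sigma$, with $\mathfrak A_\sigma^{S_\sigma}=\mathfrak H_\sigma$. The $H$-shtukas with $r$ legs of types in $D$ are cycles of middle dimension on the corresponding stacks of $G$-shtukas. Integration over them gives an $S_\sigma$-invariant functional $z_r$ on $\mathfrak A_\sigma\otimes M^{\otimes r}$ (see §§7–8). On $\mathfrak H_\sigma$ we have $z_0=P$.

**Theorem B.** *Let $D$ be critical and $\sigma$ elliptic. There are tensors $Z_r\in(M^{\otimes r})^*$, depending only on $(M,\Phi)$, and a single linear form $c$ on $\mathfrak A_\sigma$, such that for all $r\geq0$*
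$$z_r=c\otimes Z_r,\qquad \langle Z_r,Z_r\rangle=(-\log q)^{-r}\Lambda^{(r)}(\tfrac12).$$
*If some $z_r$ is non-zero, then the least such $r$ is $\dim M^\Phi$.*

The number $\dim M^\Phi$ is zero exactly when $L(\frac12,\sigma,\mathbb S)\neq0$. It equals the order of vanishing if $\Phi$ is semisimple.

**Corollary C.** *If $\sigma$ is elliptic and $P$ is non-zero on $\mathfrak H_\sigma$, then $L(\frac12,\sigma,\mathbb S)\ne0$. This applies in particular to the following pairs.*

| $G$ | $H$ | $\mathbb S$ |
|---|---|---|
| $\mathrm{SO}_m\times \mathrm{SO}_{m+1}$, $m\ge3$ | $\mathrm{SO}_m$ | $\mathrm{std}\otimes\mathrm{std}$ |
| $\mathrm{PGSp}_6\times \mathrm{PGSp}_4$ | $\mathrm G(\mathrm{Sp}_4\times \mathrm{Sp}_2)/\mathbb G_m$ | $\mathrm{spin}_7\otimes\mathrm{spin}_5$ |
| $\mathrm{PGL}_4\times \mathrm{PGL}_2$ | $(\mathrm{GL}_2\times \mathrm{GL}_2)/\mathbb G_m$ | $(\wedge^2\otimes\mathrm{std}_2)\oplus\mathrm{std}_4\oplus\mathrm{std}_4^*$ |
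| $\mathrm{PGL}_{2n}$ | $(\mathrm{GL}_n\times \mathrm{GL}_n)/\mathbb G_m$ | $\mathrm{std}\oplus\mathrm{std}^*$ |

We do not determine $c$, so we do not prove the converse implications. We also do not treat non-split groups or number fields. For our split groups the stacks with an odd number of such legs are empty, so Theorem B has content for even $r$.

### 1.2. Related work

On the local side, the regularity conjecture of [AG] over $\mathbb C$ and van Dijk's conjecture were recently proved [LXY, Ge].

Theorem A is predicted by Gaitsgory–Nadler [GN], Sakellaridis–Venkatesh [SV] and Ben-Zvi–Sakellaridis–Venkatesh [BZSV]. The first line of the table gives one direction of the Gross–Prasad conjecture [GGP]. The next two lines are models of Wan–Zhang [WZ]. Over number fields, such implications are known for particular families; see [FJ, JZ, PWZ].

The relation between shtukas and higher derivatives was discovered by Yun–Zhang [YZ] for $\mathrm{PGL}_2$. The work closest to Part 2 is by Liu–Wang [LW] and Wang [Wa1, Wa2], in the everywhere unramified case. Following [BZSV], they let a Clifford algebra act on the period of a Hecke eigensheaf, and they relate Frobenius traces to special cycles. The Clifford relation, the tensors $Z_r$, and the expression of their norms as derivatives come from [LW].

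We use no eigensheaves, and this is what allows arbitrary level. We prove two relations directly for the cycles. One comes from exchanging two legs and the other from the partial Frobenius. Together they have a one-dimensional space of solutions.

The algebra in §3 is the Plancherel algebra of [BZSV], studied also in [BFN, Gin]. The identification of its closed orbit for symmetric pairs rests on Nadler [Nad] and Chen–Nadler [CN].

### 1.3. Structure of the paper

In §2 we recall the results on shtukas that we use. In §3 we define $\widehat G_X^+$. In §4 we extend the period to the cohomology of shtukas, and in §5 we prove Theorem A.

In §6 we compute the effect of exchanging two legs. In §7 we construct $\sigma$-isotypic classes. In §8 we prove Theorem B and Corollary C. Appendix A contains the linear algebra.

# Part 1. Periods and functoriality

## 2. Preliminaries and notation

### 2.1. Conventions

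- We fix $\sqrt q\in k$ and an isomorphism $k\cong\mathbb C$. Sheaves and cohomology are taken over $\overline{\mathbb F}_q$.
- We write $\langle r\rangle=[r](r/2)$. The commutativity constraint of the Satake category is the usual modified one. Accordingly, $\langle r\rangle$ is understood to be tensored with the $r$-th power of an odd line, so it produces no Koszul signs.
- We fix a closed point $v\notin N$, and an affine open $U\subset C-(N\cup v)$ with an étale map to $\mathbb A^1$.
- For a finite set $I$, $\mathrm{Gr}_{G,I}\to U^I$ is the Beilinson–Drinfeld Grassmannian, and $\mathrm{Hk}_{G,I}$ is its quotient by the arc group. The Satake sheaf of $V\in\operatorname{Rep}\widehat G^I$ is $\mathrm{IC}_V$. It is perverse relative to $U^I$.
- All maps induced by $H\subset G$ are denoted by $i$. On Grassmannians $i$ is a closed embedding, because $G/H$ is affine.

### 2.2. Shtukas

Let $(I_1,\dots,I_m)$ be an ordered partition of $I$. The stack $\mathrm{Sht}_G^{(I_1,\dots,I_m)}\to U^I$ classifies chains
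$$\mathcal E_0\dashrightarrow\dots\dashrightarrow\mathcal E_m={}^\tau\mathcal E_0$$
of $G$-bundles with level $N$ structure. The $j$-th modification takes place at the legs in $I_j$. Recording the modifications gives a map $\varepsilon$ to $\prod_j\mathrm{Hk}_{G,I_j}$.

**Theorem 2.1** ([Laf, §§1–3]; for (iv), [Bre, Yun]). *The following hold once the modifications are bounded.*

*(i) $\mathrm{Sht}_G$ is a Deligne–Mumford stack locally of finite type. If the arc groups are replaced by large jet groups, then $\varepsilon$ is smooth, of relative dimension equal to the dimension of their product.*

*(ii) Merging two adjacent blocks is a proper map. It is a base change of the convolution map.*

*(iii) The cyclic shift $\mathrm{Fr}_1:\mathrm{Sht}^{(I_1,\dots,I_m)}\to\mathrm{Sht}^{(I_2,\dots,I_m,I_1)}$ is a universal homeomorphism. It covers the Frobenius on $\mathrm{Hk}_{I_1}$ and the identity on the other factors.*

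*(iv) Statements (i)–(iii) also hold for $H$, and $i:\mathrm{Sht}_H\to\mathrm{Sht}_G$ is proper.*

The references for (iv) prove finiteness when all blocks are singletons. The other partitions follow by (ii), and level structures are finite étale.

Let $\mathcal H_{I,V}$ be the direct image with compact supports, to $U^I$, of the Satake sheaf on $\mathrm{Sht}_G$. It is a bounded ind-constructible complex, and it does not depend on the partition.

**Theorem 2.2** ([Laf, §§4–7], [Xu1]).

*(i) $\mathcal H_{I,V}$ is functorial in $V$ and compatible with relabelling legs and with restriction to diagonals. Adding a leg with the trivial representation gives $\mathcal H_{I,V}\boxtimes k_U$. For $I=\emptyset$ one gets the compactly supported automorphic functions.*

*(ii) The cyclic shifts induce commuting partial Frobenius operators $F_i$, whose product is the Frobenius. The sheaves $\mathcal H^j_{I,V}$ are defined and ind-lisse on all of $(C-N)^I$. The $F_i$ make their stalks into representations of $\Gamma^I$.*

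*(iii) The spherical Hecke algebra $\mathbb T=\mathcal O(\widehat G)^{\widehat G}$ at $v$ acts on $\mathcal H_{I,V}$ over $(C-N)^I$, compatibly with (i) and (ii). Suppose $V=\boxtimes V_i$ and the $i$-th leg is at $v$. Then $F_i^{\deg v}$ satisfies the characteristic polynomial of $V_i$, which has coefficients in $\mathbb T$.*

### 2.3. Parameters

We use a construction of Drinfeld, explained in [LZ]. There is a representation $\mathcal N$ of $\widehat G$ such that, functorially in $V$, the stalk of $\bigoplus_j\mathcal H^j_{I,V}$ is $(V\otimes\mathcal N)^{\widehat G}$.

Any $\gamma_1,\dots,\gamma_n\in\Gamma$ make $\mathcal N$ into a conjugation-equivariant $\mathcal O(\widehat G^n)$-module. The element $\gamma_i$ acts on a given leg through the universal element $g_i$ of the $i$-th copy of $\widehat G$. An invariant function $\varphi$ on $\widehat G^n$ acts on $\mathcal N^{\widehat G}$ as an excursion operator. On $\mathfrak H_\sigma$ it has the generalized eigenvalue $\varphi(\sigma(\gamma_1),\dots,\sigma(\gamma_n))$.

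**Theorem 2.3** ([LZ], using [Xu2]). *Let $\sigma$ be elliptic. There is a finite-dimensional representation $\mathfrak A_\sigma$ of $S_\sigma$ such that the $\sigma$-part of the cuspidal subsheaf of $\mathcal H^0_{I,\boxtimes V_i}$ is*
$$(\mathfrak A_\sigma\otimes\boxtimes_iV_{i,\sigma})^{S_\sigma}.$$
*This is compatible with the structures in Theorem 2.2. The algebra $\mathbb T$ acts on it by evaluation at $\sigma(\mathrm{Frob}_v)$.*

## 3. The dual group of $X$

### 3.1. The Plancherel algebra

Let $\omega$ be the relative dualizing complex of $\mathrm{Gr}_{H,I}\to U^I$, regarded as a complex on $\mathrm{Hk}_{H,I}$.

**Definition 3.1.** A **class** of type $V\in \operatorname{Rep}\widehat G^I$ and degree $r$ is a morphism $i^*\mathrm{IC}_V\to\omega\langle r\rangle$ on $\mathrm{Hk}_{H,I}$.

Classes are contravariant in $V$, and they restrict to diagonals by base change. We need two more operations.

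*Convolution.* Let $\alpha,\beta$ have types $V,W$ and degrees $r,s$. Let $\pi_G,\pi_H$ be the convolution maps. Define $\alpha*\beta$ as the composite
$$i^*\pi_{G*}(\mathrm{IC}_V\tilde\boxtimes\mathrm{IC}_W)\to\pi_{H*}(i^*\mathrm{IC}_V\tilde\boxtimes i^*\mathrm{IC}_W)\to\pi_{H*}\omega\langle r+s\rangle\to\omega\langle r+s\rangle .$$
Where the two sets of legs are disjoint, $\alpha*\beta$ and $\beta*\alpha$ both equal $\alpha\boxtimes\beta$.

*The Gysin map.* For the diagonal $\delta:U\to U^2$ we have $\delta^!\omega=\omega\langle-2\rangle$. So a one-leg class $c$ of type $V\otimes W$ gives a two-leg class $\delta_!c$, whose degree is greater by $2$. The classes of this form are exactly those that vanish off the diagonal. The restriction of $\delta_!c$ to the diagonal is $c$ times the Euler class of the normal bundle.

For $V\in\operatorname{Rep}\widehat G$ put
$$A_V^r=\operatorname{Hom}_{L^+H}(i^*\mathrm{IC}_V,\omega\langle r\rangle),$$
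computed on the affine Grassmannian $\mathrm{Gr}_H$. The coordinate on $U$ turns these elements into one-leg classes. Let $A$ be the graded representation of $\widehat G$ with $\operatorname{Hom}_{\widehat G}(V,A^r)=A_V^r$. Let $ab$ be the restriction of $a*b$ to the diagonal. This makes $A$ an associative algebra.

**Lemma 3.2.** *(i) Frobenius acts trivially on $A$.*

*(ii) $A$ is commutative and finitely generated, and $A^{\widehat G}=H^*(BH)$.*

*Proof.* (i) Let $V$ be irreducible and let $T_H$ be a split maximal torus of $H$. The equivariant stalks of $\mathrm{IC}_V$ at the points $t^\mu$ lie in degrees of one parity, and Frobenius acts in degree $j$ by $q^{j/2}$ (see [BY, §3]).

The Iwahori orbits pave $\mathrm{Gr}_H$ by affine spaces. Hence $H^*_{T_H}(\mathrm{Gr}_H,i^*\mathrm{IC}_V)$ is free over $H^*(BT_H)$ and has the same parity. By localization it embeds in the sum of the equivariant stalks. Finally, $A_V$ embeds in its dual over $H^*(BT_H)$, up to the Tate twists in the definition.

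(ii) We have $a*b-b*a=\delta_!c$ for some $c$. This restricts to zero at a point of the diagonal, so $ab=ba$. Finite generation is proved in [Gin, §2]. The last assertion is the case $V=k$. ∎

Let $t\in\mathbb G_m$ act on $A^r$ by $t^r$. Then $A^{\widehat G\times\mathbb G_m}=k$, so $\operatorname{Spec}A$ has a unique closed $\widehat G\times\mathbb G_m$-orbit.

**Definition 3.3.** $\widehat G_X^+$ is the stabilizer of a point of this orbit.

This group is reductive. By the Luna Slice Theorem [Lun], $\operatorname{Spec}A$ retracts equivariantly onto the closed orbit. So **the stabilizer of any point of $\operatorname{Spec}A$ is conjugate into $\widehat G_X^+$.**

### 3.2. Symmetric pairs

**Proposition 3.4.** *Let $q$ be odd and $H=G^\theta$. Then $\widehat G_X^+=\widehat G_X\cdot\{(2\rho_X(t),t)\}$.*

For the proof we need the following result on the corresponding complex pair. Let $\mathrm{Gr}_{\mathbb R}$ be the affine Grassmannian of the associated real form. Let $\mathbf 1$ be the unit sheaf on it, and $\psi$ the real nearby cycles functor.

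**Theorem 3.5.** *(i) [Nad] The subquotients of the sheaves $\bigoplus_j{}^pH^j\psi(\mathrm{IC}_V)$ form a tensor category equivalent to $\operatorname{Rep}\widehat G_X$. The functor $V\mapsto\bigoplus_j{}^pH^j\psi(\mathrm{IC}_V)$ is the tensor functor of restriction. The grading by $j$ is given by $2\rho_X$, which centralizes $\widehat G_X$.*

*(ii) [CN, §1] Suppose $G^\theta$ is connected. Then $\psi(\mathrm{IC}_V)$ is semisimple. There is an equivalence between $G(\mathbb C[[t]])$-equivariant complexes on $X(\mathbb C((t)))$ and equivariant complexes on $\mathrm{Gr}_{\mathbb R}$. It matches the unit objects and the Hecke actions of $\operatorname{Rep}\widehat G$.*

*Proof of Proposition 3.4.* Since $q$ is odd, $(G,H,\theta)$ lifts to the Witt vectors of $\overline{\mathbb F}_q$. The Satake sheaves and their convolution extend over this base. The complexes $i^*\mathrm{IC}_V$ are constant along the Iwahori orbits of $\mathrm{Gr}_H$, so their equivariant cohomology is the same on both fibres. Hence we may compute $A$ over $\mathbb C$.

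By proper base change, $A$ is the de-equivariantized Ext algebra of the unit object on $X(\mathbb C((t)))$. Left and right conventions do not matter here, because reversing modifications identifies $A$ with its Chevalley twist. By Theorem 3.5(ii),
$$A_V^r=\operatorname{Hom}(\psi(\mathrm{IC}_V),\mathbf 1[r]).$$

Taking perverse cohomology turns such a morphism into a $\widehat G_X$-invariant functional on the part of $V$ of $2\rho_X$-weight $-r$. By Theorem 3.5(i), this defines an equivariant algebra homomorphism $A\to\mathcal O(\widehat G/\widehat G_X)$. It is onto because $\psi(\mathrm{IC}_V)$ is semisimple. So $\widehat G/\widehat G_X$ is the closed orbit, and $(2\rho_X(t),t)$ fixes its base point. ∎

## 4. Periods on the cohomology of shtukas

Let $\alpha_j$ be classes of types $V_j\in\operatorname{Rep}\widehat G^{I_j}$ and degrees $r_j$. Put $V=\boxtimes V_j$ and $r=\sum r_j$, and let $p:\mathrm{Sht}_H^{(I_1,\dots,I_m)}\to U^I$ be the projection.

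By Theorem 2.1(i), $\varepsilon^*(\boxtimes\,\omega)=p^!k$. Since $i$ is proper, we can define
$$P_{\alpha_1,\dots,\alpha_m}:\ \mathcal H_{I,V}\xrightarrow{\,i^*\,}p_!\varepsilon^*(\boxtimes\, i^*\mathrm{IC}_{V_j})\xrightarrow{\boxtimes\alpha_j}p_!p^!k\langle r\rangle\longrightarrow k_{U^I}\langle r\rangle .$$
For $I=\emptyset$ this is the period $P$, for a suitable Haar measure.

**Proposition 4.1.** *(i) The construction is functorial in the $V_j$ and commutes with restriction to diagonals. Inserting a leg with the class $1\in A^0$ amounts to taking the external product with $k_U$.*

*(ii) $P_{\dots,\alpha,\beta,\dots}=P_{\dots,\alpha*\beta,\dots}$.*

*(iii) For $\xi\in H_c^*(U^I,\mathcal H_{I,V})$ we have $\int P_{\dots,\delta_!c,\dots}(\xi)=\int P_{\dots,c,\dots}(\delta^*\xi)$.*

*(iv) Let $a_1,\dots,a_m$ be one-leg classes coming from $A$. Then $P_{a_1,\dots,a_m}\circ F_1$ equals $\mathrm{Frob}_1^*P_{a_2,\dots,a_m,a_1}$, followed by the Frobenius structure of $k\langle r_1\rangle$ on the first factor $U$.*

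*Proof.* Statements (i) and (iii) express the compatibility of trace maps with base change and with composition.

For (ii), use Theorem 2.1(ii) and proper base change for both groups. The three arrows that define $\alpha*\beta$ become restriction to $\mathrm{Sht}_H$, the map $\alpha\boxtimes\beta$, and the trace along the merging map.

We prove (iv). The cyclic shifts for $G$ and $H$ commute with $i$, and $a_1$ is Frobenius invariant by Lemma 3.2. A universal homeomorphism identifies dualizing complexes, compatibly with traces. So we must check that $\varepsilon^*(\boxtimes\,\omega)=p^!k$ matches two such identifications: the one for $\mathrm{Fr}_1$, and the one for the Frobenius of the first Grassmannian.

They differ by an automorphism of a dualizing complex, which is a locally constant function. We evaluate it on the smooth dense open part where each modification has a fixed type. Let $\nu$ be the type of the first modification. On this part it is enough to compare the degrees of the two maps.

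A preimage of a chain under $\mathrm{Fr}_1$ is a leg together with a modification $\mathcal E_0\dashrightarrow\mathcal E_1$ whose Frobenius twist is prescribed. So $\mathrm{Fr}_1$ is a base change of the relative Frobenius of the space of such modifications of $\mathcal E_1$. Hence both degrees equal $q^{1+\dim\mathrm{Gr}_{H,\nu}}$. ∎

## 5. Proof of Theorem A

**Step 1. Equivariance.** Let $a\in A^r_V$ and $b\in A_W^s$. Then $P_{a,b}$ induces a map of ind-lisse sheaves
$$\mathcal H^{-r-s}_{\{1,2\},V\boxtimes W}\to k(r/2)\boxtimes k(s/2).$$
By Proposition 4.1(ii), it agrees with the map induced by $P_{b,a}$ off the diagonal, and hence everywhere. By (iv) it therefore commutes with both partial Frobenius operators. So it is $\Gamma\times\Gamma$-equivariant on stalks.

By (i) and (ii), its restriction to the diagonal is $P_{ab}$. Thus, for $\gamma\in\Gamma$ acting on the first leg,
$$P_{ab}(\gamma x)=\chi(\gamma)^{r/2}P_{ab}(x),\qquad x\in(V\otimes W\otimes\mathcal N)^{\widehat G}.\tag{1}$$

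**Step 2. The fixed point ideal.** The functionals $P_a$ are natural in $V$. So they come from a $\widehat G$-invariant pairing $\langle\ ,\ \rangle:A\times\mathcal N\to k$, with $\langle1,f\rangle=P(f)$.

Fix $\gamma_1,\dots,\gamma_n\in\Gamma$ and put $t_i=\chi(\gamma_i)^{-1/2}$. Extend the pairing to $\mathcal O(\widehat G^n)\otimes A$ by $\langle\varphi\otimes y,x\rangle=\langle y,\varphi x\rangle$. Let $J$ be the ideal generated by the elements
$$t_i^r\,a(g_iu)-a(u),\qquad a\in A_V^r,\ u\in V .$$
An invariant functional that vanishes on invariants is zero. Hence (1) says that the product of such a generator with any $b(w)$ pairs to zero with $\mathcal N$. The elements $b(w)$ span $A$, so $\langle J,\mathcal N\rangle=0$.

The zero set of $J$ consists of the points $(g_1,\dots,g_n,y)$ such that every $(g_i,t_i)$ fixes $y\in\operatorname{Spec}A$. Put
$$Y=\{(g_i)\in\widehat G^n:(g_i,t_i)\in\widehat G_X^+\text{ for all }i\}.$$
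Let $\varphi\in\mathcal O(\widehat G^n)^{\widehat G}$ vanish on $Y$. Every stabilizer is conjugate into $\widehat G_X^+$, so $\varphi$ vanishes on the zero set of $J$. Hence $\varphi^m\in J$ for some $m$, and $P(\varphi^mf)=0$ for all $f$. Since $P\neq0$ on $\mathfrak H_\sigma$, we get
$$\varphi(\sigma(\gamma_1),\dots,\sigma(\gamma_n))=0.\tag{2}$$

**Step 3. Conjugacy.** The Zariski closure of the image of $(\sigma,\chi^{-1/2})$ is reductive, because $\sigma$ is semisimple. Choose the $\gamma_i$ so that their images generate a dense subgroup of it. This is possible because compact $\ell$-adic Lie groups are topologically finitely generated.

For a reductive subgroup $R'$ of a reductive group $R$, the map $R'^n/\!/R'\to R^n/\!/R$ is finite [Vin]. So the image of $Y$ in $\widehat G^n/\!/\widehat G$ is closed. By (2), the tuple $(\sigma(\gamma_i),t_i)$ has the same invariants as some tuple in $\widehat G_X^+$. We may take the latter to have closed $\widehat G_X^+$-orbit.

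A tuple has closed orbit exactly when the algebraic group it generates is reductive [Ric]. So both tuples have closed $\widehat G$-orbits, and they are conjugate. This proves the first assertion. The second follows from Proposition 3.4. ∎

# Part 2. Central values and derivatives

## 6. Exchanging two legs

For a dominant coweight $\mu$ of $H$, let $\mu^*=-w_0\mu$, and let $V_\mu$ be the irreducible representation of $\widehat G$ with extremal weight $\mu$. Put $Y_\mu=\mathrm{Gr}_{H,\mu}\subset\mathrm{Gr}_{G,\mu}$ and
$$e(\mu)=\dim\mathrm{Gr}_{G,\mu}-2\dim Y_\mu .$$

**Definition 6.1.** A finite set $D=D^*$ of dominant coweights of $H$ is **critical** if:

(i) every $\nu\in D$ is minuscule for $G$ and has $e(\nu)=1$;

(ii) $e(\mu)>0$ for every non-zero dominant $\mu\le\nu+\nu'$ with $\nu,\nu'\in D$;

(iii) $\int_{Y_\nu}c_n(\mathcal N_\nu)\neq0$ for every $\nu\in D$, where $n=\dim Y_\nu$ and $\mathcal N_\nu$ is the normal bundle of $Y_\nu$ in $\mathrm{Gr}_{G,\nu}$.

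Fix such a set. Each $\nu\in D$ is also minuscule for $H$, so $Y_\nu$ is smooth and projective. By (i), the restriction of $\mathrm{IC}_{V_\nu}$ to $Y_\nu$ is $\omega_{Y_\nu}\langle1\rangle$. So the fundamental class of $Y_\nu$ is an element $a_\nu\in A^1_{V_\nu}$. Put $a=\sum a_\nu\in A^1_{\mathbb S}$.

Let $\alpha_{12}$ and $\alpha_{21}$ be the two convolutions of $a$ with itself, with the legs taken in the indicated order. Both have type $\mathbb S\boxtimes\mathbb S$. The goal of this section is the following form of the commutation relation of [BZSV, LW].

**Proposition 6.2.** *There is a $\widehat G$-invariant symplectic form $\Omega$ on $\mathbb S$ such that $\alpha_{12}-\alpha_{21}=\delta_!\Omega$.*

Here $\Omega$ is regarded as a class of degree $0$ by composing it with $1\in A^0$.

*Proof.* We treat each summand $V_\nu\boxtimes V_{\nu'}$ separately.

**Step 1. A canonical commutator.** Off the diagonal, both classes are the fundamental class of the family $Y^\circ$ with fibres $Y_\nu\times Y_{\nu'}$. Both classes are defined with support in the closure $\overline Y$ of $Y^\circ$. Over the diagonal, the fibre of $\overline Y$ is $\overline{Y_{\nu+\nu'}}$.

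Use the long exact sequence for $Y^\circ\subset\overline Y$. On $Y^\circ$, the classes of degree $j$ form the equivariant cohomology group $H^{j-2}(Y^\circ)$. This vanishes for $j=1$. So the difference is $\delta_!\Omega$ for a *unique* class $\Omega$ of degree $0$ with support in $\overline{Y_{\nu+\nu'}}$.

**Step 2. The commutator is a bilinear form.** The stalks of a Satake sheaf along $\mathrm{Gr}_{G,\mu}$ lie in degrees at most $-\dim\mathrm{Gr}_{G,\mu}$. So the stratum $Y_\mu$ carries no classes of degree less than $e(\mu)$.

By condition (ii), only the base point can contribute to $\Omega$. Its contribution is $\operatorname{Hom}_{\widehat G}(V_\nu\otimes V_{\nu'},k)$. Since $\nu$ and $\nu'$ are minuscule, the base point lies in $\overline{Y_{\nu+\nu'}}$ only if $\nu'=\nu^*$.

Thus $\Omega$ is an invariant form on $\mathbb S$ that pairs $V_\nu$ only with $V_{\nu^*}$. It is alternating by uniqueness. By Schur's lemma, it remains to show that each of these pairings is non-zero.

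**Step 3. Non-vanishing.** By uniqueness, $\Omega$ is compatible with étale maps of curves. So we may compute it on $\mathbb A^1$, equivariantly for scaling. Let $\hbar$ be the weight of the tangent line at $0$. Restriction to the origin gives
$$\hbar\,\Omega=a_\nu a_{\nu^*}-a_{\nu^*}a_\nu .\tag{3}$$

Let $E\subset\mathrm{Gr}_{G,\nu}\tilde\times\mathrm{Gr}_{G,\nu^*}$ be the fibre of convolution over the base point. It is a section of the first projection. Its class is a generator $u$ of $(V_\nu\otimes V_{\nu^*})^{\widehat G}$. At the torus fixed point $(\mu,-\mu)$, the normal weights of $E$ are $\hbar-\beta$, where $\beta$ runs over the $2n+1$ roots of $G$ with $\beta(\mu)=1$.

Let $u'$ be the generator defined by the opposite order of the legs. For $\hbar=0$, the classes $u$ and $u'$ restrict at corresponding fixed points to $\prod(-\beta)$ and $\prod\beta$. These restrictions are compatible with changing the order. Indeed, this is clear off the diagonal, and the equivariant cohomology of the fibres is a local system. Hence $u'=-u$.

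The value of $a_\nu a_{\nu^*}$ on $u$ is the integral of $[E]$ over $Y_\nu\tilde\times Y_{\nu^*}$. For $x\in\operatorname{Lie}T_H$, localization gives
$$\Theta(x,\hbar)=\sum_{\mu\in W_H\nu}\ \frac{\prod_{\beta\in\mathfrak g/\mathfrak h,\ \beta(\mu)=1}(\hbar-\beta(x))}{\prod_{\beta\in\mathfrak h,\ \beta(\mu)=1}\beta(x)}=\int_{Y_\nu}c_{n+1}(\mathcal N_\nu^*\otimes\hbar).$$
The products run over weights, with multiplicity. The last integral is equivariant, so $\Theta$ is a linear form in $(x,\hbar)$.

Replacing $\mu$ by $-\mu$ shows that the value of $a_{\nu^*}a_\nu$ on $u'$ is $\Theta(-x,\hbar)$. By (3),
$$\hbar\,\Omega(u)=\Theta(x,\hbar)+\Theta(-x,\hbar)=2(-1)^n\hbar\int_{Y_\nu}c_n(\mathcal N_\nu).$$
This is non-zero by condition (iii). ∎

## 7. Isotypic classes

From now on $\sigma$ is elliptic. The Zariski closure of its image is reductive with finite centre, so all its characters have finite order. By [LLaf], every $V_\sigma$ is pure of weight $0$.

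Let $\mathfrak m\subset\mathbb T$ be the maximal ideal of $\sigma(\mathrm{Frob}_v)$. Put $M_c=H^1_c(U,\mathbb S_\sigma)$ and $\mathcal H_r=\mathcal H_{\{1,\dots,r\},\mathbb S^{\boxtimes r}}$. Theorem 2.3 and the Künneth formula give a map
$$(\mathfrak A_\sigma\otimes M_c^{\otimes r})^{S_\sigma}\to H^r_c(U^r,\mathcal H_r^0).\tag{4}$$
Its image is killed by $\mathfrak m$. To integrate these classes over cycles, we must lift them from the sheaf $\mathcal H^0_r$ to the complex $\mathcal H_r$.

**Proposition 7.1.** *The map $H_c^r(U^r,\tau_{\le0}\mathcal H_r)\to H^r_c(U^r,\mathcal H_r^0)$ is bijective on $\mathfrak m$-power torsion.*

For the proof we need the following lemma.

**Lemma 7.2.** *For $j<0$, the localization of $\mathcal H_r^j$ at $\mathfrak m$ is zero.*

*Proof.* The sheaf is ind-lisse, so it is enough to consider the stalk at $(v,\dots,v)$. Let $\phi=\prod F_i^{\deg v}$ be the Frobenius of this point.

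By Theorem 2.2(iii), $\phi$ satisfies a monic polynomial $R\in\mathbb T[t]$. Its roots modulo $\mathfrak m$ are products of eigenvalues of $\sigma(\mathrm{Frob}_v)$, so they have absolute value $1$.

On the other hand, each element $x$ of the stalk comes from $H_c^j$ of a stack of finite type, with coefficients of weight $0$. By [Del], $x$ is killed by $Q(\phi)$ for some monic $Q\in k[t]$ whose roots have absolute value less than $1$. The resultant of $R$ and $Q$ kills $x$ and does not lie in $\mathfrak m$. ∎

*Proof of Proposition 7.1.* By the lemma, every element of the kernel or the cokernel is killed by some $t\in\mathbb T-\mathfrak m$. Such a $t$ is invertible modulo every power of $\mathfrak m$. This gives injectivity.

It also shows that a class $y$ killed by $\mathfrak m^n$ has some lift $x$. The module $\mathfrak m^nx$ is finitely generated and lies in the kernel. So it is killed by some $t\notin\mathfrak m$, and we may take $t\equiv1$ modulo $\mathfrak m^n$. Then $tx$ is the required lift. ∎

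**Definition 7.3.** For $\xi\in\mathfrak A_\sigma\otimes M_c^{\otimes r}$, average $\xi$ over $S_\sigma$ and apply (4). Let $\tilde\xi$ be the lift of the result given by Proposition 7.1. Put
$$z_r(\xi)=\int_{U^r}P_{a,\dots,a}(\tilde\xi).$$

By construction, this is the sum of the integrals of $\tilde\xi$ over the stacks of $H$-shtukas with modifications of types $(\nu_1,\dots,\nu_r)\in D^r$.

## 8. Proof of Theorem B and Corollary C

### 8.1. Two relations

For $m,m'\in M_c$ put $B(m,m')=\int_U\Omega(m\cup m')$. This form is symmetric, and it is invariant under $\Phi$ and $S_\sigma$.

Fix $f\in\mathfrak A_\sigma$. Define a functional $z$ on the tensor algebra of $M_c$ by $z(x)=z_r(f\otimes x)$ for $x\in M_c^{\otimes r}$.

**Proposition 8.1.** *For $m,m'\in M_c$ and homogeneous tensors $x,y$ we have*
$$z(x\,m\,m'\,y)+z(x\,m'\,m\,y)=B(m,m')\,z(xy),\tag{5}$$
$$z(\Phi m\cdot x)=(-1)^{\deg x}z(x\cdot m).\tag{6}$$

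*Proof.* We use five operations: relabelling legs, the partial Frobenius, restriction to a diagonal, applying $\Omega$, and integrating out a trivial leg. Each of them commutes with $\mathbb T$ and with averaging over $S_\sigma$, and is compatible with the map in Proposition 7.1. By the uniqueness in that proposition, each commutes with $\xi\mapsto\tilde\xi$.

Take $\xi=f\otimes x\,m\,m'\,y$. By Proposition 4.1(ii),
$$\int P_{\dots,\alpha_{12},\dots}(\tilde\xi)=z(x\,m\,m'\,y),\qquad \int P_{\dots,\alpha_{21},\dots}(\tilde\xi)=-z(x\,m'\,m\,y).$$
The sign appears because relabelling exchanges two classes of degree $1$.

By Propositions 6.2 and 4.1(iii), the difference of these integrals is $\int P_{\dots,\Omega,\dots}(\delta^*\tilde\xi)$. After applying $\Omega$, the merged leg is trivial and carries the class $\Omega(m\cup m')\in H_c^2(U)$. Integrating it out gives $B(m,m')z(xy)$. This proves (5).

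Now take $\xi=f\otimes m\,x$. The operator $F_1$ replaces $m$ by $q^{1/2}\Phi m$. Frobenius acts by $q^{-1/2}$ on $k\langle1\rangle$ and by $q$ on $H^2_c(U)$. So Proposition 4.1(iv) says that $z(\Phi m\cdot x)$ is the integral of $\tilde\xi$ with the legs in the order $(2,\dots,r,1)$. Relabelling moves $m$ past $x$, which gives (6). ∎

### 8.2. Proof of Theorem B

The map $M_c\to M$ is onto. By Poincaré duality, $B$ descends to a non-degenerate form on $M$. The kernel $R$ is a quotient of the sum of the stalks of $j_*\mathbb S_\sigma$ at the points of $C-U$. These have weights at most $0$ [Del, 1.8.1], so $1-\Phi$ is invertible on $R$.

Let $m\in R$. By (5), $m$ anticommutes with every element of $M_c$ inside $z$. Then (6) gives $z((1-\Phi)m\cdot x)=0$ for all $x$. Hence $z$ vanishes on every tensor with a factor in $R$, and $z_r$ factors through $\mathfrak A_\sigma\otimes M^{\otimes r}$.

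By Proposition A.1, the solutions of (5) and (6) on $M$ form a line $kZ$. Hence $z=c(f)Z$, and $c$ is linear in $f$. The remaining assertions are parts (ii) and (iii) of the same proposition. ∎

### 8.3. Proof of Corollary C

If $P\ne0$ on $\mathfrak H_\sigma$, then $z_0\neq0$. So $M^\Phi=0$ and $\Lambda(\frac12)\ne0$.

It remains to find critical sets for the four pairs. In each case the listed coweights are minuscule for $G$, and conditions (i) and (ii) of Definition 6.1 follow from the formula for $e$. Below, $h$ denotes the hyperplane class.

1. Take $D=\{(1,0,\dots,0)\}$. Here $e(\mu)=\sum|\mu_i|$. The variety $Y_\nu$ is a quadric of dimension $m-2$, and $c(\mathcal N_\nu)=(1+h)^{m+1}/(1+2h)$. The Chern number is $2\lfloor m^2/4\rfloor$.

2. Take $D=\{(\frac12,\frac12;\frac12)\}$. For dominant coweights, $e(x_1,x_2;y)=2\max(x_1,y)+2\max(x_2,y)-2y$. We have $Y_\nu=\mathrm{LG}(2,4)\times\mathbb P^1$ and $\mathcal N_\nu=(\mathcal Q\boxtimes\mathcal O(1))\oplus\mathrm{Sym}^2\mathcal Q$, where $\mathcal Q$ is the dual tautological bundle. The Chern number is $16$.

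3. Let the second $\mathrm{GL}_2$ map onto $\mathrm{PGL}_2$. Take $D=\{(1,0;1,0),(1,0;0,0),(0,-1;0,0)\}$. Here $e(x;y)=\sum_{i,j}|x_i-y_j|-|x_1-x_2|$. The normal bundles are $\mathcal O(1,1)^2\oplus\mathcal O(0,2)$ on $\mathbb P^1\times\mathbb P^1$, and twice $\mathcal O(1)^2$ on $\mathbb P^1$. The Chern numbers are $6,2,2$.

4. Take $D=\{\nu,\nu^*\}$ with $\nu=(1,0,\dots,0;0)$. The coweights in condition (ii) have the form $(x;0)$, and
$$e(x;0)=n\sum|x_i|-\sum_{i<j}|x_i-x_j|\ge\sum|x_i|.$$
The normal bundle is $\mathcal O(1)^n$ on $\mathbb P^{n-1}$. The Chern number is $n$. ∎

# Appendix A. Twisted traces on a Clifford algebra

Let $(M,B)$ be a non-degenerate quadratic space and $\Phi\in\mathrm O(M)$. Part (iii) below is the computation of [LW].

**Proposition A.1.** *(i) The functionals on the tensor algebra of $M$ that satisfy (5) and (6) form a line $kZ$.*

*(ii) The least $r$ with $Z_r\ne0$ is $\dim M^\Phi$.*

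*(iii) After rescaling $Z$,*
$$\sum_r\langle Z_r,Z_r\rangle\frac{t^r}{r!}=e^{-t\dim M/2}\det(1-e^t\Phi).$$

*Proof.* By (5), a solution is a functional on the Clifford algebra. Identify this algebra with $\bigwedge M$ in the usual filtered way, and let $\partial_m$ be contraction with $B(m,\cdot)$. Then
$$mx=m\wedge x+\tfrac12\partial_mx,\qquad(-1)^{\deg x}xm=m\wedge x-\tfrac12\partial_mx .$$
So (6) says that $z\in\bigwedge M^*$ is killed by the transposes of the operators
$$(\Phi-1)m\wedge{}+\tfrac12\partial_{(\Phi+1)m},\qquad m\in M.$$

Since $B((\Phi-1)m,(\Phi+1)m)=0$, these operators form a maximal isotropic subspace of $M\oplus M^*$, acting on the spinor module $\bigwedge M^*$. By the theory of pure spinors [Che, Ch. III], their common kernel is a line. It is spanned by the exponential of a $2$-form, multiplied by the exterior product of a basis of $B(M^\Phi,\cdot)$. This proves (i) and (ii).

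For an orthogonal direct sum, $Z$ is the graded tensor product of the solutions for the summands. So both sides of (iii) are multiplicative. We check the basic cases.

- On a line with $\Phi=-1$ or $\Phi=1$, the left side is a non-zero multiple of $\cosh(t/2)$ or $\sinh(t/2)$ respectively.
- On a hyperbolic plane, take dual isotropic eigenvectors $p,p'$ with eigenvalues $\lambda,\lambda^{-1}$. We may take $Z(pp')=1$, $Z(p'p)=-\lambda$ and $Z(1)=1-\lambda$. The left side is $1+\lambda^2-2\lambda\cosh t$, which is $-\lambda$ times the right side.

This proves (iii) for semisimple $\Phi$.

The line $kZ$ varies algebraically with $\Phi$, so by density the left side is always a multiple of the right side. The set of $\Phi$ for which this multiple is zero is closed and invariant under conjugation. It contains no semisimple element, so it is empty. ∎

Putting $t=(\frac12-s)\log q$ in (iii) gives the norm formula of Theorem B.
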